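\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\topn}{\mathrm{top}}
\newcommand{\Q}{\mathcal{Q}}

\title{Tight Approximations for Clustering with Asymmetric Norm Objectives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study $k$-clustering in which the objective is a monotone, not necessarily symmetric, norm of the vector of distances from the points to the centers. This includes Socially Fair Clustering, $(p,q)$-Fair Clustering, cascaded norms with any number of levels, and robust clustering over polyhedral uncertainty sets. We show that the best polynomial-time approximation factor depends on how the norm is given.

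For a norm given by an oracle, we obtain an $O(\sqrt k)$-approximation, which is optimal up to $O(\sqrt{\log k})$. For a norm given by a linear program of size $L$, we obtain an $O(k^{1/3+\eps}\log^{1/3}L)$-approximation. We prove that the exponent $1/3$ is optimal under the randomized Exponential Time Hypothesis. For cascaded norms of polylogarithmic depth we lower the exponent to $2/7$, close to the conjectured lower bound of $1/4$ for two levels. Finally, for norms computable in polynomial time, a $k^{1/3-\eps}$-approximation is impossible unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
\end{abstract}

\section{Introduction}
Most centroid-based clustering problems ask for $k$ centers that minimize some norm of the vector of distances from the points to the centers. Every monotone \emph{symmetric} norm admits a constant-factor approximation~\cite{CS}. Fairness and robustness requirements, however, treat different points differently, and the resulting norms are not symmetric.

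The best known example is Socially Fair (or Robust) $k$-Median, which minimizes the largest cost of $n$ groups~\cite{AGGN,ABV,GSV}. Its approximability is $\Theta(\log n/\log\log n)$~\cite{MV,BCMN}. Chlamt\'a\v{c}, Makarychev and Vakilian~\cite{CMV} introduced $(p,q)$-Fair Clustering, where group costs are weighted $\ell_p$-norms and are combined by an $\ell_q$-norm. They gave a constant-factor approximation for fixed $p\le q$ and an $O(k^{(p-q)/(2pq)})$-approximation for $p\ge q$. They also gave polynomial lower bounds under a Dense versus Random conjecture. Abbasi et al.~\cite{Abbasi} then formulated the problem for all monotone norms and for cascades with many levels. They gave approximation schemes for structured metrics whose running time is exponential in $k$. We are not aware of nontrivial polynomial-time guarantees for either of these two general problems.

\begin{definition}[\bf Norm $k$-Clustering]
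An instance consists of clients $P$, facilities $F$, a metric $d$ on $P\cup F$, an integer $k$, and a function $f:\mathbb R_{\ge0}^P\to\mathbb R_{\ge0}$ that is monotone, subadditive and positively homogeneous. We call any such function a \emph{norm}. For $C\subseteq F$, let $d_C=(d(j,C))_{j\in P}$ and $\cost(C)=f(d_C)$. The goal is to find a set of at most $k$ centers of minimum cost. We denote this minimum by $\OPT$.
\end{definition}

We consider three ways of specifying $f$.
\begin{itemize}
\item An \emph{arbitrary norm} is given by an evaluation oracle.
\item An \emph{LP norm} of size $L$ is given by $L$ linear inequalities in variables $(v,z)$. For $v\ge0$, we have $f(v)\le1$ if and only if $(v,z)$ is feasible for some $z$.
\item A \emph{cascaded norm}~\cite{Abbasi} is given by a directed acyclic graph of size $G$ and depth $\Delta$. The sources are the coordinates, every other node computes a weighted $\ell_p$-norm of its inputs (with its own $p\in[1,\infty]$), and the sink computes $f$.
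\end{itemize}

\begin{remark}
By duality, $f(v)=\max_{y\in U}\langle y,v\rangle$ is an LP norm whenever $U$ is a polytope of nonnegative demand vectors given by linear constraints, possibly with auxiliary variables. So LP norms capture Robust $k$-Median with exponentially many scenarios. Up to a constant factor, they also capture all cascaded norms (Section~\ref{sec:relax-cascade}).
\end{remark}

\subsection{Our Results and Techniques.}
Throughout, $\eps\in(0,1)$ is an arbitrary constant, on which hidden constants and the exponents of running times may depend. Our main result determines the approximability of LP norms.

\begin{theorem}[LP norms]\label{thm:lp}
There is a randomized polynomial-time $O(k^{1/3+\eps}\log^{1/3}L)$-approximation algorithm for Norm $k$-Clustering with LP norms.
\end{theorem}

\begin{theorem}[Hardness]\label{thm:hard}
Fix $\eps,c>0$. Even on uniform metrics with $O(k)$ points, no randomized polynomial-time algorithm has approximation factor
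\begin{enumerate}
\item[(a)] $k^{1/3-\eps}\log^cL$ for LP norms, unless 3SAT has a randomized $2^{o(N)}$-time algorithm;
\item[(b)] $k^{1/3-\eps}$ for LP norms with $L=k^{O(1)}$, unless the Hypergraph Dense versus Random Conjecture of~\cite{CDM} fails;
\item[(c)] $k^{1/3-\eps}$ for norms computable in polynomial time, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:lp} applies to cascaded norms of any depth, with $L=G^{O(1)}$. Shallow cascades admit a smaller exponent.

\begin{theorem}[Cascaded norms]\label{thm:cascade}
There is a randomized polynomial-time $O(k^{2/7+\eps}\Delta^2\log^3G)$-approximation algorithm for Norm $k$-Clustering with cascaded norms.
\end{theorem}

\begin{theorem}[Arbitrary norms]\label{thm:oracle}
There is a deterministic polynomial-time $O(\sqrt k)$-approximation algorithm for Norm $k$-Clustering with an evaluation oracle. No algorithm making polynomially many queries has factor $o(\sqrt{k/\log k})$.
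\end{theorem}

The lower bound in Theorem~\ref{thm:oracle} is a direct consequence of~\cite{SF}.

Two gaps remain. For cascaded norms, the best lower bound we know is the conjectured exponent $1/4$ for Min $s$-Union~\cite{CDM}, which is $(\infty,1)$-Fair Clustering on a uniform metric. We do not close the gap between $1/4$ and $2/7$. For norms computed by polynomial-time programs, our results place the exponent between $1/3$ and $1/2$.

\paragraph{Overview of our algorithms.}
We first remove the metric. At a loss of $k^\eps$, clustering reduces to \emph{selection}: given a norm on $O(k)$ coordinates, find many coordinates whose indicator vector has small norm. The reduction uses the filtering of~\cite{LV,Charikar}, applied to \emph{increments} of distances so that the losses of successive steps add. It also uses a projection inequality from~\cite{CKY}.

For LP norms, we solve a Sherali--Adams relaxation~\cite{SA} with mean $\bar w$. Let $w^{(j)}$ be the mean conditioned on selecting item $j$. Adding up $t$ of the points $w^{(j)}$ selects $t$ items at cost $t$. We instead add up the \emph{deviations} of these points from their average, and then add $\rho\bar w$. This costs only $\rho$, but it may violate an inequality of the linear program. We show that if a violation is likely, then reweighting by the slack of that inequality concentrates the marginals. When $\rho^3$ slightly exceeds the number of items, this can happen only $O(1/\eps)$ times.

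Reweighting is a standard tool for hierarchies~\cite{BKS}, and slacks serve as densities in~\cite{CLRS}. Our linear correction resembles the first-order term of pseudo-calibration~\cite{BHKKMP}, used here for rounding.

For cascades, a failure of random sampling gives more information. It yields a partition of the items into positively correlated blocks, and we can then sample whole blocks. These two steps play the roles of the ``hair'' and ``backbone'' steps of~\cite{BCCFV,CDM}.

\paragraph{Overview of the lower bounds.}
We start from a selection instance with a nearly linear gap on a very large ground set. We then compress the ground set by representing each element by a small random set, as the inner code does in a concatenated code. For part~(a), the starting instance bundles clauses as in~\cite{Zuck,DM}. For part~(c), it follows the use of list decoding by Dobzinski and Vondr\'ak~\cite{DV}, with the codes of~\cite{PV,GUV}.

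\subsection{Paper Organization.}
Section~\ref{sec:relax} defines the selection problem and its relaxations. Section~\ref{sec:red} states the reduction, whose proof is in Appendix~\ref{app:red}. Section~\ref{sec:round} presents the rounding procedure. Sections~\ref{sec:lp}, \ref{sec:cascade} and~\ref{sec:oracle} treat LP norms, cascaded norms and arbitrary norms. Appendix~\ref{app:hard} proves Theorem~\ref{thm:hard}.

\section{Convex Programming Relaxations}\label{sec:relax}
We write $x(U)=\sum_{j\in U}x_j$, and $\topn_t(x)$ for the sum of the $t$ largest coordinates of $x$. The $j$th unit vector is $e_j$.

\begin{definition}
Let $g$ be a norm on a set $[m]$ of \emph{items}, and let $t\ge1$ be an integer. A set $S\subseteq[m]$ is \emph{$\alpha$-good} if $1\le|S|\le t$ and $g(\one_S)\le\alpha|S|/t$. An \emph{$\alpha$-selector} either returns an $\alpha$-good set or correctly reports that no set $S$ of $t$ items has $g(\one_S)\le1$.
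\end{definition}

Let $H=2\ln(2m)$. Then $H\ge\sum_{i\le m}1/i$ and $H\ge\ln(mH)$. Sorting the coordinates gives the following.

\begin{observation}\label{obs:level}
For $x\ge0$ and $U\subseteq[m]$ with $x(U)>0$, we can find $W\subseteq U$ and $\theta>0$ such that $x_j\ge\theta$ on $W$ and $\theta|W|\ge x(U)/H$.
\end{observation}

\subsection{Convex Relaxation for LP Norms.}
Let $g$ be an LP norm, and add the inequalities $0\le x_j\le1$ to its description. With $w=(x,z)$, write the resulting polyhedron as $\Q=\{w:\ell_1(w),\dots,\ell_L(w)\ge0\}$. We call the affine functions $\ell_i$ \emph{slacks}. In particular, $x_j$ and $1-x_j$ are slacks.

A \emph{pseudo-expectation of level $r$} is a linear functional $\pE$ on polynomials in $w$ of degree at most $r$ such that $\pE[1]=1$ and
\begin{align}
\pE[\ell_{i_1}\cdots\ell_{i_a}]&\ge0&&\forall a\le r,\ \forall i_1,\dots,i_a\in[L],\label{eq:sa1}\\
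\pE[(x_j^2-x_j)\,p]&=0&&\forall j\in[m],\ \forall p\text{ with }\deg p\le r-2.
\end{align}
The \emph{level-$r$ relaxation} asks for such a functional with $\sum_j\pE[x_j]=t$. For constant $r$, this is a linear program of polynomial size. It is feasible if some set of $t$ items has norm at most $1$, since we can evaluate polynomials at the corresponding point of $\Q$.

The \emph{mean} $\bar w=(\bar x,\bar z)=\pE[w]$ lies in $\Q$, so $g(\bar x)\le1$. We call $\bar x_j$ the \emph{marginal} of item $j$. If $r\ge2$ and $\ell$ is a slack with $\ell(\bar w)>0$, the \emph{reweighting}
\[\pE^\ell[p]=\pE[\ell p]/\pE[\ell]\]
is a pseudo-expectation of level $r-1$. For $\bar x_j>0$, let $w^{(j)}\in\Q$ be the mean of the reweighting by $x_j$. Its $x_j$-coordinate is $1$, and
\begin{equation}\label{eq:bayes}
Y_\ell(j):=\frac{\ell(w^{(j)})}{\ell(\bar w)}=\frac{\pE^\ell[x_j]}{\bar x_j}\in\Bigl[0,\frac1{\bar x_j}\Bigr].
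\end{equation}
If $\ell(\bar w)=0$, then $\ell(w^{(j)})=0$ as well, because $0\le\pE[x_j\ell]\le\pE[\ell]$ by~\eqref{eq:sa1}.

\subsection{Convex Relaxation for Cascaded Norms.}\label{sec:relax-cascade}
A \emph{sum-max circuit} is a cascade in which every gate computes either a nonnegative linear combination or the maximum of its inputs.

Every cascade of size $G$ and depth $\Delta$ is within a constant factor of a sum-max circuit of size $G^{O(1)}$ and depth $O(\Delta\log G)$. To see this, write each weighted $\ell_p$-norm as a scaling followed by a balanced binary tree of two-dimensional $\ell_p$-norms. The depth becomes $\Delta'=O(\Delta\log G)$. On the nonnegative quadrant, a two-dimensional $\ell_p$-norm is within a factor $1+1/\Delta'$ of a maximum of $O(\Delta')$ nonnegative linear functions: take tangents in evenly spaced directions. Rounding all coefficients with relative error $1/\Delta'$, the total distortion is $O(1)$.

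Let $g_u$ be the norm computed at gate $u$ of a sum-max circuit for $g$. We use a variable $z_u\ge0$ for each gate, where $z_u$ means $x_j$ for the $j$th input. We impose $z_u\ge\sum_va_{uv}z_v$ at sum gates, $z_u\ge z_v$ for each input $v$ of a max gate, and $z_{\rm sink}\le1$. This describes $g$ as an LP norm, and every point of $\Q$ satisfies $z_u\ge g_u(x)$.

We add one more family of constraints. For every gate $u$, nonempty $X\subseteq[m]$ and $\mu\in[m]$, with $\lambda=\min_{j\in X}g_u(e_j)$, we require
\begin{equation}\label{eq:extra}
\mu^2\,\pE[z_u]\ge\lambda\,\pE\bigl[2\mu\,x(X)-x(X)^2\bigr].
\end{equation}
These constraints hold at integral points. Indeed, the bracket is at most $\mu^2$ and vanishes when $x(X)=0$, while $z_u\ge\lambda$ when $x(X)\ge1$. Rearranging~\eqref{eq:extra} shows that, for $\lambda>0$,
\begin{equation}\label{eq:pair}
\lambda\,\bar x(X)\ge\mu\bar z_u\quad\Longrightarrow\quad\pE[x(X)^2]\ge\mu\,\bar x(X).
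\end{equation}
There are exponentially many such constraints, so we use round-or-cut as in~\cite{CMV}. Our rounding procedure will either succeed or exhibit a violated constraint~\eqref{eq:extra}, which we pass to the ellipsoid method.

\section{Reduction to Selection}\label{sec:red}
We may assume $\OPT>0$, since the case $\OPT=0$ is easy to recognize and solve. If $O$ is optimal, then $\OPT$ lies between $\max_jd(j,O)f(e_j)$ and $|P|$ times this number. By trying polynomially many values, we may therefore assume that we know a number $B\in[2\OPT,4\OPT]$.

\begin{theorem}\label{thm:red}
Let $\alpha\ge1$. Suppose we have an $\alpha$-selector for the norms $g(x)=f(Dx)$, where $D$ is any nonnegative matrix with at most $2k$ columns. Then we can compute an $O(\alpha k^\eps)$-approximation for Norm $k$-Clustering with objective $f$, in polynomial time and with polynomially many calls to the selector.
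\end{theorem}

The proof uses the following two lemmas, which we also need in Section~\ref{sec:oracle}. All three proofs are in Appendix~\ref{app:red}.

\begin{lemma}\label{lem:proj}
Every nonempty $K\subseteq F$ has a subset $K^*$ with $|K^*|\le k$ and $f(d_{K^*}-d_K)\le2\OPT$.
\end{lemma}

\begin{lemma}\label{lem:filter}
Let $A\subseteq K\subseteq F$, $\gamma\in(0,1/2]$ and $k'\ge0$ be given. Suppose that some $K'$ with $K\setminus A\subseteq K'\subseteq K$ satisfies $|K'\cap A|\le k'$ and $f(d_{K'}-d_K)\le B$. Then in polynomial time we can find $K''\subseteq K$ with
\[|K''|\le|K\setminus A|+(1+2\gamma)k'\qquad\text{and}\qquad\cost(K'')\le3\,\cost(K)+6B/\gamma.\]
\end{lemma}

\section{A Randomized Rounding}\label{sec:round}
Fix a pseudo-expectation of level at least $2$. Fix a set $W$ of at least $t$ items, all with marginals at least $1/(mH)$. Let $\Gamma\ge1$ and $\rho$ satisfy
\begin{equation}\label{eq:rho}
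\rho^2\ge96\,t\,\Gamma H\ln(4L),
\end{equation}
and put $\eta=\rho/(4tH)$. We view $Y_\ell$ from~\eqref{eq:bayes} as a random variable, with $j$ uniform in $W$.

\begin{definition}
A \emph{boost} is a slack $\ell$ with $\ell(\bar w)>0$, together with a number $\tau\ge1$, such that $\phi=\Pr[Y_\ell\ge\tau]$ satisfies $\tau^2\phi\ge\Gamma$ and $\tau\phi\ge\eta$.
\end{definition}

To look for a boost, it suffices to try the values $\tau=Y_\ell(j)$. If there is none, we round as follows.
\begin{itemize}
\item Sample $j_1,\dots,j_t$ independently and uniformly from $W$, and output $S=\{j_1,\dots,j_t\}$.
\end{itemize}

\begin{lemma}\label{lem:round}
If there is no boost, then with probability at least $1/4$ we have $|S|\ge t/4$ and $g(\one_S)\le\rho$.
\end{lemma}
\begin{proof}
We have $|S|\le t$ and $\E|S|\ge(1-1/e)t$. Hence $|S|\ge t/4$ with probability at least $1/2$. To bound the cost, consider the point
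\[w^*=(x^*,z^*)=\bar w+\frac1\rho\sum_{i=1}^t\Bigl(w^{(j_i)}-\frac1{|W|}\sum_{j\in W}w^{(j)}\Bigr).\]
We show that with probability at least $3/4$, $w^*\in\Q$ and $x^*\ge\one_S/\rho$. This gives $g(\one_S)\le\rho\,g(x^*)\le\rho$.

The point $w^*$ is an affine combination of $\bar w$ and the points $w^{(j)}$. So a slack that vanishes at $\bar w$ also vanishes at $w^*$. Every other slack satisfies
\begin{equation}\label{eq:slack}
\ell(w^*)=\ell(\bar w)\Bigl(1+\frac1\rho\Bigl(\sum_{i=1}^tY_\ell(j_i)-t\,\E Y_\ell\Bigr)\Bigr).
\end{equation}
Let $T=\max(1,\Gamma/\eta)$ and $Z_\ell=\min(Y_\ell,T)$. By~\eqref{eq:rho}, $T\le\rho/2$. Since there is no boost, $\Pr[Y_\ell\ge\tau]$ is at most $\Gamma/\tau^2$ for $1\le\tau<T$, and at most $\eta/\tau$ for $\tau\ge T$. Also $Y_\ell\le mH$. Integrating these tail bounds gives
\[\E Z_\ell^2\le1+2\Gamma\ln(mH)\le3\Gamma H,\qquad\E[Y_\ell-Z_\ell]\le\eta\ln(mH)\le\frac\rho{4t}.\]
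Independent nonnegative random variables $X_i$ satisfy~\cite{Maurer}
\[\Pr\Bigl[\sum_iX_i\le\sum_i\E X_i-a\Bigr]\le\exp\Bigl(-\frac{a^2}{2\sum_i\E X_i^2}\Bigr).\]
For $X_i=Z_\ell(j_i)$ and $a=\rho/4$, this is at most $\exp(-\rho^2/(96t\Gamma H))\le1/(4L)$. By a union bound, with probability at least $3/4$, every slack with $\ell(\bar w)>0$ satisfies
\begin{equation}\label{eq:trunc}
\sum_{i=1}^tZ_\ell(j_i)\ge t\,\E Y_\ell-\rho/2.
\end{equation}
Since $Y_\ell\ge Z_\ell$, \eqref{eq:slack} and~\eqref{eq:trunc} imply $w^*\in\Q$.

Finally, let $j\in S$ and take the slack $\ell=x_j$. Then $Y_\ell(j)=1/\bar x_j$, so the term of $j$ exceeds its truncation by at least $1/\bar x_j-T$. Applying~\eqref{eq:slack} and~\eqref{eq:trunc} again,
\[x_j^*\ge\bar x_j\Bigl(1+\frac1\rho\Bigl(-\frac\rho2+\frac1{\bar x_j}-T\Bigr)\Bigr)\ge\frac1\rho.\qedhere\]
\end{proof}

\section{Approximation Algorithm for LP Norms}\label{sec:lp}
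In this section, $\Gamma=(2m)^\eps$ and $\rho=5H\,(m\Gamma\ln(4L))^{1/3}$.

\begin{lemma}\label{lem:lp}
LP norms have a $4\rho$-selector that runs in expected polynomial time.
\end{lemma}
\begin{proof}
Solve the relaxation of level $\lfloor4/\eps\rfloor+2$. If it is infeasible, report that no set of $t$ items has norm at most $1$. Otherwise we maintain a pseudo-expectation, a set $W$, and a number $\theta$ such that all marginals in $W$ are at least $\theta$ and
\begin{equation}\label{eq:inv}
\theta^2|W|\ge\frac{t^2}{mH^2},\qquad\theta|W|\ge\frac t\rho.
\end{equation}
Initially, Observation~\ref{obs:level} gives $\theta|W|\ge t/H$, which implies both inequalities. The first inequality implies $\theta\ge t/(mH)$. We repeat the following step, which has three cases.

\medskip\noindent\textbf{Case 1: $|W|\le t$ or $\theta\ge1/\rho$.}
Return any set $S$ of $\min(t,|W|)$ items of $W$. Since $\theta\one_S\le\bar x$, we have $g(\one_S)\le1/\theta$. If $|W|\le t$, this is at most $\rho|S|/t$ by~\eqref{eq:inv}. Otherwise it is at most $\rho=\rho|S|/t$.

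\medskip
In the remaining cases, $|W|>t$ and $\theta<1/\rho$. Hence $t<mH/\rho$ and $\rho^2/t>\rho^3/(mH)$, so~\eqref{eq:rho} holds.

\medskip\noindent\textbf{Case 2: there is no boost.}
Run the rounding of Section~\ref{sec:round} until it gives a $4\rho$-good set. By Lemma~\ref{lem:round}, this takes at most four trials in expectation.

\medskip\noindent\textbf{Case 3: there is a boost $(\ell,\tau)$.}
Replace $\pE$ by $\pE^\ell$, replace $W$ by $W'=\{j\in W:Y_\ell(j)\ge\tau\}$, and replace $\theta$ by $\theta'=\tau\theta$. By~\eqref{eq:bayes}, the new marginals in $W'$ are at least $\theta'$. We have $\theta'^2|W'|=\theta^2|W|\cdot\tau^2\phi\ge\theta^2|W|$. Using $\theta<1/\rho$ and $\rho^3\ge4mH^3$, we also have
\[\theta'|W'|=\frac{\theta^2|W|}{\theta}\cdot\tau\phi\ge\frac{t^2\rho}{mH^2}\cdot\frac\rho{4tH}\ge\frac t\rho.\]
So~\eqref{eq:inv} is preserved.

\medskip
Each boost multiplies $\theta$ by $\tau\ge\sqrt\Gamma=(2m)^{\eps/2}$, and $(2m)^{-2}\le\theta\le1$ at all times. So Case~3 occurs at most $4/\eps$ times, and the level never drops below $2$.
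\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
If $f$ is an LP norm of size $L$ and $D$ has $m\le2k$ columns, then $f(Dx)$ is an LP norm of size at most $L+4k$, including the inequalities $0\le x_j\le1$. Apply Theorem~\ref{thm:red} and Lemma~\ref{lem:lp}, and rescale $\eps$.
\end{proof}

\section{Approximation Algorithm for Cascaded Norms}\label{sec:cascade}
Let $g$ be computed by a sum-max circuit with $G$ gates and depth $\Delta$. Put $\kappa=\Delta^2\log G$ and $\rho=m^{2/7}$. In this section, $\lesssim$ and $\gtrsim$ hide factors polylogarithmic in $m$. We assume that $m$ exceeds a large constant, since otherwise we can try all sets.

Call a nonzero vector $v\ge0$ \emph{useful} if $g(v)\lesssim\kappa\rho\cdot\topn_t(v)/t$. Applying Observation~\ref{obs:level} to the $t$ largest coordinates of a useful vector gives an $\alpha$-good set with $\alpha\lesssim\kappa\rho$.

A pseudo-expectation has \emph{profile $(M,\mu)$} if some set of $\lesssim M$ items has total marginal $\gtrsim\mu$. In that case $\topn_t(\bar x)\gtrsim\mu\min(1,t/M)$, so
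\begin{equation}\label{eq:terminal}
\rho\mu\ge\max(t,M)\quad\Longrightarrow\quad\bar x\text{ is useful.}
\end{equation}

The first lemma says that if independent sampling is expensive, then some single gate is responsible.

\begin{lemma}\label{lem:conc}
Let $v^1,\dots,v^n\ge0$ have disjoint supports, let $\xi_1,\dots,\xi_n$ be independent $0$-$1$ random variables, and let $(\bar x,\bar z)\in\Q$. Suppose that every gate $u$, including the inputs, satisfies $b_u:=\E\max_a\xi_ag_u(v^a)\le\beta\bar z_u$. Then $\E\,g(\sum_a\xi_av^a)=O(\kappa\beta)$.
\end{lemma}
\begin{proof}
Let $Z_u=g_u(\sum_a\xi_av^a)$. At an input, $\E Z_u=b_u$, because the supports are disjoint. At a sum gate, $\E Z_u=\sum_va_{uv}\E Z_v$. We claim that at a max gate $u$ with inputs $v$,
\begin{equation}\label{eq:maxgate}
\E Z_u\le(1+1/\Delta)\max_v\E Z_v+2(1+\Delta\ln G)\,b_u.
\end{equation}
Given this, induction shows that a gate of height $i$ has $\E Z_u\le(1+1/\Delta)^i\bigl(1+2i(1+\Delta\ln G)\bigr)\beta\bar z_u$. The lemma follows since $\bar z_{\rm sink}\le1$.

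To prove~\eqref{eq:maxgate}, we may assume $b_u>0$. Call $a$ \emph{large} if $g_u(v^a)>2b_u$, and \emph{small} otherwise. By Markov's inequality, no large index is chosen with probability at least $1/2$. Considering the events that exactly one is chosen gives $\sum_{a\text{ large}}\E[\xi_a]\,g_u(v^a)\le2b_u$.

For an input $v$ of $u$, let $Z'_v=g_v(\sum_{a\text{ small}}\xi_av^a)/(2b_u)$. The norm $g_v$ is a maximum of nonnegative linear functions. So setting one $\xi_a$ to zero decreases $Z_v'$ by an amount in $[0,1]$, and these amounts sum to at most $Z_v'$. A function of independent variables with these two properties is called self-bounding. It satisfies $\ln\E e^{\delta Z_v'}\le(e^\delta-1)\E Z_v'$ for all $\delta\ge0$~\cite{BLM}. With $\delta=1/\Delta$,
\[\E\max_vZ'_v\le\frac1\delta\ln\sum_v\E e^{\delta Z_v'}\le\Delta\ln G+(1+1/\Delta)\max_v\E Z_v'.\]
Multiplying by $2b_u$ and adding the contribution of the large indices gives~\eqref{eq:maxgate}.
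\end{proof}

Next we apply the lemma to blocks of items. For a set $X$ of items with positive marginals, let $v^X$ be the vector $\pE[x(X)\,x]/\bar x(X)$ with its coordinates outside $X$ set to zero. In particular, $v^{\{j\}}=e_j$.

\begin{lemma}\label{lem:step}
Let $\pE$ have level at least $2$. Let $X_1,\dots,X_n$ be disjoint sets of sizes between $b$ and $3b$, where $1\le b\le t\le nb$. Suppose that all their items have marginals at least $\theta\gtrsim1/m$, and that $\pE[x(X_a)^2]\ge\mu\,\bar x(X_a)$ for all $a$, where $\mu\ge1$. Then in expected polynomial time we can find either a useful vector, or a gate $u$ with $\bar z_u>0$, a number $\lambda>0$ and a set $A\subseteq[n]$ such that
\[|A|\le\frac{2nb}t,\qquad g_u(v^{X_a})\ge\lambda\ \ \forall a\in A,\qquad\lambda|A|\ge\frac{n\rho\mu}t\,\bar z_u.\]
In the second case, the reweighting by $z_u$ has profile $(nb^2/t,\ \theta nb\rho\mu/t)$.
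\end{lemma}
\begin{proof}
Write $v^a=v^{X_a}$. The point $\pE[x(X_a)\,w]/\bar x(X_a)$ is a convex combination of points $w^{(j)}$, so it lies in $\Q$. Thus for every gate $u$,
\begin{equation}\label{eq:gate}
g_u(v^a)\,\bar x(X_a)\le\pE[z_u\,x(X_a)]\le|X_a|\,\bar z_u.
\end{equation}
In particular, $g_u(v^a)\le\bar z_u/\theta$. Let $p=t/(nb)$, $\beta=\rho\mu/b$ and $A_{u,\lambda}=\{a:g_u(v^a)\ge\lambda\}$.

Suppose that $\lambda\min(1,p|A_{u,\lambda}|)>\beta\bar z_u$ for some $u$ and $\lambda$. Let $A$ consist of $\min(|A_{u,\lambda}|,\lceil1/p\rceil)$ elements of $A_{u,\lambda}$. Then $A$ has the stated properties. The set $\bigcup_{a\in A}X_a$ has at most $6nb^2/t$ items. By~\eqref{eq:gate}, its total marginal after reweighting by $z_u$ is at least $|A|\,\theta b\,\lambda/\bar z_u\ge\theta nb\rho\mu/t$.

Otherwise, choose each block independently with probability $p$. For every gate $u$,
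\[b_u\le\int_0^{\bar z_u/\theta}\min(1,\beta\bar z_u/\lambda)\,d\lambda\lesssim\beta\bar z_u.\]
By Lemma~\ref{lem:conc} and Markov's inequality, with probability at least $3/4$ the sum of the chosen vectors $v^a$ has norm $\lesssim\kappa\beta$. With probability at least $1/2$, at least $\lfloor np\rfloor=\lfloor t/b\rfloor$ blocks are chosen. If both events occur, keep exactly $\lfloor t/b\rfloor$ of the blocks and let $v$ be the sum of their vectors. The coordinates of each $v^a$ sum to at least $\mu$, and $v$ is supported on at most $3t$ items. So $\topn_t(v)\ge\mu t/(6b)=\beta t/(6\rho)$, and $v$ is useful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cascade}]
By Section~\ref{sec:relax-cascade} and Theorem~\ref{thm:red}, it suffices to find a useful vector, given a solution of the level-$3$ relaxation, or else a violated constraint~\eqref{eq:extra}.

If $t\le\rho$, then $e_j$ is useful for any $j$ with $\bar x_j>0$, since $w^{(j)}\in\Q$ gives $g(e_j)\le1$. If $t\ge m^{5/7}$, then~\eqref{eq:terminal} applies to the profile $(m,t)$. Otherwise, take $W$ and $\theta$ from Observation~\ref{obs:level}, and let $N=|W|$, so that $t/H\le\theta N\le t$. If $N<12t$, then~\eqref{eq:terminal} applies to the profile $(t,t)$. So assume $N\ge12t$. Below, we stop whenever Lemma~\ref{lem:step} returns a useful vector.

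\medskip\noindent\textbf{Case $m^{2/7}<t\le m^{4/7}$.}
Apply Lemma~\ref{lem:step} to the singletons of $W$, with $b=\mu=1$. This gives profile $(m/t,\rho)$. If $t\ge m^{3/7}$, then~\eqref{eq:terminal} applies.

Otherwise, Observation~\ref{obs:level} gives a set $W'$ of $\lesssim m/t$ items whose new marginals are at least $\theta'$, with $\theta'|W'|\gtrsim\rho$. If $|W'|<t$, then~\eqref{eq:terminal} applies, since $\rho^2\ge t$. If not, apply Lemma~\ref{lem:step} to the singletons of $W'$, obtaining profile $(m/t^2,\rho^2/t)$. Now~\eqref{eq:terminal} applies, since $\rho^3=m^{6/7}\ge\max(t^2,m/t)$.

\medskip\noindent\textbf{Case $m^{4/7}<t<m^{5/7}$.}
We first build blocks, without reweighting. Let $\mu=\lfloor\theta N\rho/(2t)\rfloor$, so that $\mu\gtrsim\rho$. While at least $N/2$ items of $W$ remain, apply Lemma~\ref{lem:step} to the remaining items as singletons. It returns a set $A$ of at most $2N/t$ items with $g_u(e_j)\ge\lambda$ on $A$ and $\lambda\bar x(A)\ge\mu\bar z_u$. Either the constraint~\eqref{eq:extra} for $(u,A,\mu)$ is violated, or~\eqref{eq:pair} gives
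\begin{equation}\label{eq:block}
\pE[x(A)^2]\ge\mu\,\bar x(A).
\end{equation}
In the latter case, remove $A$ and continue.

Property~\eqref{eq:block} is preserved under disjoint unions, because $\pE[x_jx_{j'}]\ge0$. Merge the removed sets greedily into blocks of sizes between $b=\lceil N/t\rceil$ and $3b$, discarding fewer than $b$ items. The number $n$ of blocks satisfies $N\ge nb\ge(N/2-b)/3\ge N/12\ge t$. Also $b\le t$. So Lemma~\ref{lem:step} applies to these blocks and gives profile $((m/t)^2,\rho^2)$. Finally,~\eqref{eq:terminal} applies, since $\rho^3=m^{6/7}\ge\max(t,(m/t)^2)$.
\end{proof}

\section{Approximation Algorithm for Arbitrary Norms}\label{sec:oracle}
\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Apply Lemma~\ref{lem:filter} with $A=K=F$, $k'=k$ and $\gamma=1/(2\sqrt k)$. An optimal solution serves as $K'$, and $\cost(F)\le\OPT$. We obtain at most $k+\sqrt k$ centers of cost $O(\sqrt k)\,\OPT$.

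While the current set $K$ has more than $k$ centers, delete the center whose removal increases the cost least. By Lemma~\ref{lem:proj}, deleting any center of $K\setminus K^*$ increases the cost by at most $2\OPT$. So the final cost is $O(\sqrt k)\,\OPT$.

For the lower bound, let $y^2=\omega(\log m)$, $s=y\sqrt m/5$ and $\beta=y^2/5$, and let $R$ be a random $s$-subset of $[m]$. Svitkina and Fleischer~\cite{SF} show that polynomially many queries cannot distinguish the monotone submodular functions $\min(|S|,s)$ and $\min(|S|,s,\beta+|S\setminus R|)$. Their Lov\'asz extensions are norms, and each evaluation of an extension takes $m$ queries to the set function. On the uniform metric on $[m]$ with $k=m-s$, the optimum is $s$ for the first norm and at most $\beta$ for the second. The ratio $s/\beta=\sqrt m/y$ rules out every factor $o(\sqrt{k/\log k})$.
\end{proof}

\begin{thebibliography}{99}\small
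\bibitem{Abbasi} F. Abbasi, S. Banerjee, J. Byrka, P. Chalermsook, A. Gadekar, K. Khodamoradi, D. Marx, R. Sharma, J. Spoerhase. Parameterized approximation schemes for clustering with general norm objectives. FOCS 2023.
\bibitem{ABV} M. Abbasi, A. Bhaskara, S. Venkatasubramanian. Fair clustering via equitable group representations. FAccT 2021.
\bibitem{AGGN} B. Anthony, V. Goyal, A. Gupta, V. Nagarajan. A plant location guide for the unsure. Math. Oper. Res., 2010.
\bibitem{BHKKMP} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.
\bibitem{BKS} B. Barak, J. Kelner, D. Steurer. Rounding sum-of-squares relaxations. STOC 2014.
\bibitem{BCCFV} A. Bhaskara, M. Charikar, E. Chlamt\'a\v{c}, U. Feige, A. Vijayaraghavan. Detecting high log-densities. STOC 2010.
\bibitem{BCMN} S. Bhattacharya, P. Chalermsook, K. Mehlhorn, A. Neumann. New approximability results for the robust $k$-median problem. SWAT 2014.
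\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart. A sharp concentration inequality with applications. Random Struct. Algorithms, 2000.
\bibitem{CS} D. Chakrabarty, C. Swamy. Approximation algorithms for minimum norm and ordered optimization problems. STOC 2019.
\bibitem{CLRS} S. O. Chan, J. Lee, P. Raghavendra, D. Steurer. Approximate constraint satisfaction requires large LP relaxations. FOCS 2013.
\bibitem{Charikar} M. Charikar, S. Guha, \'E. Tardos, D. Shmoys. A constant-factor approximation algorithm for the $k$-median problem. JCSS, 2002.
\bibitem{CDM} E. Chlamt\'a\v{c}, M. Dinitz, Y. Makarychev. Minimizing the union: tight approximations for small set bipartite vertex expansion. SODA 2017.
\bibitem{CMV} E. Chlamt\'a\v{c}, Y. Makarychev, A. Vakilian. Approximating fair clustering with cascaded norm objectives. SODA 2022.
\bibitem{CKY} M. Chrobak, C. Kenyon, N. Young. The reverse greedy algorithm for the metric $k$-median problem. Inf. Process. Lett., 2006.
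\bibitem{Dinur} I. Dinur. The PCP theorem by gap amplification. JACM, 2007.
\bibitem{DM} I. Dinur, P. Manurangsi. ETH-hardness of approximating 2-CSPs and directed Steiner network. ITCS 2018.
\bibitem{DV} S. Dobzinski, J. Vondr\'ak. From query complexity to computational complexity. STOC 2012.
\bibitem{GSV} M. Ghadiri, S. Samadi, S. Vempala. Socially fair $k$-means clustering. FAccT 2021.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. Geometric Algorithms and Combinatorial Optimization. Springer, 1988.
\bibitem{GUV} V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. JACM, 2009.
\bibitem{IPZ} R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? JCSS, 2001.
\bibitem{LV} J.-H. Lin, J. Vitter. $\eps$-approximations with minimum packing constraint violation. STOC 1992.
\bibitem{MV} Y. Makarychev, A. Vakilian. Approximation algorithms for socially fair clustering. COLT 2021.
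\bibitem{Maurer} A. Maurer. A bound on the deviation probability for sums of non-negative random variables. J. Inequal. Pure Appl. Math., 2003.
\bibitem{PV} F. Parvaresh, A. Vardy. Correcting errors beyond the Guruswami--Sudan radius in polynomial time. FOCS 2005.
\bibitem{SA} H. Sherali, W. Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. SIAM J. Discrete Math., 1990.
\bibitem{SF} Z. Svitkina, L. Fleischer. Submodular approximation: sampling-based algorithms and lower bounds. SIAM J. Comput., 2011.
\bibitem{Zuck} D. Zuckerman. On unapproximable versions of NP-complete problems. SIAM J. Comput., 1996.
\end{thebibliography}

\appendix
\section{Proofs of Lemmas~\ref{lem:proj} and~\ref{lem:filter} and Theorem~\ref{thm:red}}\label{app:red}
\begin{proof}[Proof of Lemma~\ref{lem:proj}]
Let $O$ be optimal, and let $K^*$ consist of one nearest center in $K$ for each $o\in O$. If $o$ serves client $j$, then $d(j,K^*)\le d(j,o)+d(o,K)\le2d(j,o)+d(j,K)$. So $0\le d_{K^*}-d_K\le2d_O$.
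\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Consider variables $0\le a_{jc}\le y_c\le1$ for $j\in P$ and $c\in K$, subject to $\sum_ca_{jc}=1$, $y(A)\le k'$, and $y_c=1$ for $c\notin A$. Define the nonnegative increments
\[\delta_j=\sum_ca_{jc}\bigl(d(j,c)-d(j,K)\bigr).\]
The set $K'$ gives a solution with $f(\delta)\le B$. Since $f$ is convex, the ellipsoid method~\cite{GLS} finds a solution with $f(\delta)\le2B$, using only evaluations of $f$.

Let $r_j=d(j,K)+\delta_j/\gamma$. By Markov's inequality, the ball $\{c\in K:d(j,c)\le r_j\}$ has $y$-mass at least $1-\gamma$. Scan the clients in order of increasing $r_j$, and keep each ball that is disjoint from those kept earlier. Let $K''$ consist of $K\setminus A$ and one center from each kept ball that is contained in $A$. There are at most $k'/(1-\gamma)\le(1+2\gamma)k'$ such balls.

Every kept ball contains a center of $K''$. The ball of any client $j$ meets a kept ball of radius at most $r_j$. So $d(j,K'')\le3r_j$, and $\cost(K'')\le3\,\cost(K)+3f(\delta)/\gamma$.
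\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Lemma~\ref{lem:filter} with $A=K=F$, $k'=k$ and $\gamma=1/2$ gives at most $2k$ centers of cost $O(B)$. From now on, let $\gamma=k^{-\eps}/10$.

We describe a \emph{phase} that takes a set $K$ with excess $s=|K|-k\in[1,k]$. It returns a set with excess at most $5\gamma s$ and cost at most $3\,\cost(K)+6\alpha B/\gamma$. After at most $\lceil1/\eps\rceil$ phases, the excess is less than $1$ and the cost is $O(\alpha k^\eps)B$, as required.

\medskip\noindent\textbf{The selection instance.}
Assign each client $j$ to a nearest center $c(j)\in K$, and let $\delta_j=d(j,K\setminus\{c(j)\})-d(j,K)$. For $x\in\mathbb R_{\ge0}^K$, define
\[g(x)=f\bigl((\delta_jx_{c(j)})_{j\in P}\bigr)/B.\]
Let $K^*$ be as in Lemma~\ref{lem:proj}. If $c(j)\notin K^*$, then $\delta_j\le d(j,K^*)-d(j,K)$. Hence $g(\one_{K\setminus K^*})\le1$.

Let $t=\lceil\gamma s\rceil$ and start with $A=\emptyset$. While $|A|<2s$, run the selector with parameter $t$ on the items $K\setminus A$, and add the returned set to $A$. Stop early if the selector reports that no set of $t$ items has norm at most $1$. At the end $|A|\le3s$, so subadditivity gives $g(\one_A)\le\alpha|A|/t\le3\alpha/\gamma$.

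\medskip\noindent\textbf{Case $|A|\ge2s$.}
Let $\sigma(c)$ be the center of $K\setminus\{c\}$ nearest to $c$, with ties broken by a fixed order on pairs. The edges $\{c,\sigma(c)\}$ form a forest, which we $2$-color as in~\cite{Charikar}. Let $\Lambda$ be the larger color class within $A$. Then $|K\setminus\Lambda|\le k$, and $\sigma(c)\notin\Lambda$ for all $c\in\Lambda$.

Consider a client $j$ with $c=c(j)\in\Lambda$, and let $c'$ be nearest to $j$ in $K\setminus\{c\}$. Then
\[d(j,\sigma(c))\le d(j,c)+d(c,c')\le2d(j,c)+d(j,c')=3d(j,K)+\delta_j.\]
So $\cost(K\setminus\Lambda)\le3\,\cost(K)+B\,g(\one_A)$, and we return $K\setminus\Lambda$.

\medskip\noindent\textbf{Case $|A|<2s$.}
The selector stopped early, so at most $t-1$ centers of $K\setminus K^*$ lie outside $A$. Thus $K'=K^*\cup(K\setminus A)$ has at most $k+t-1$ centers, and $f(d_{K'}-d_K)\le B$. Apply Lemma~\ref{lem:filter} with $k'=\min(|A|,\,k+t-1-|K\setminus A|)$. It returns at most $k+(t-1)+2\gamma|A|\le k+5\gamma s$ centers, of cost at most $3\,\cost(K)+6B/\gamma$.
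\end{proof}

\section{Hardness of Approximation}\label{app:hard}
Logarithms in this appendix are base $2$. We use the following Chernoff bound: if $X$ is a sum of independent indicators and $a\ge6\E X$, then $\Pr[X\ge a]\le2^{-a}$.

All three parts of Theorem~\ref{thm:hard} go through the same promise problem. In \emph{$(R,M)$-Gap Selection}, we are given a norm $h$ on a ground set $\Omega$ and must distinguish between two cases.
\begin{itemize}
\item \textbf{Yes:} some $T\subseteq\Omega$ with $|T|=R$ has $h(\one_T)\le1$.
\item \textbf{No:} $\topn_R(\mu)\le M\,h(\mu)$ for all $\mu\ge0$.
\end{itemize}
The ground set may be far larger than $R$. The next lemma compresses it to $R^3$ points.

\begin{lemma}\label{lem:compress}
Let $|\Omega|\le2^b$, and let $R$ be large. A randomized reduction maps $(R,M)$-Gap Selection to Norm $k$-Clustering on the uniform metric with $R^3$ points and $k=\Theta(R^3)$. With probability at least $0.9$, we have $\OPT\le1$ in the Yes case and $\OPT=\Omega(R/(b+M\log R))$ in the No case. If $h$ is an LP norm, then so is the new norm, with $O(|\Omega|+R^3)$ additional inequalities.
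\end{lemma}
\begin{proof}
Let $m=R^3$, $s=\lceil R^2/2\rceil$ and $k=m-s$. For each $\sigma\in\Omega$, draw $R$ points of $[m]$ independently and uniformly, and let $Y_\sigma$ be the set of points drawn. Define $f(v)$ to be the least $\lambda$ for which there are $\mu,\xi\ge0$ with
\begin{equation}\label{eq:newnorm}
v\le\xi+\sum_{\sigma\in\Omega}\mu_\sigma\one_{Y_\sigma},\qquad h(\mu)\le\lambda,\qquad\|\mu\|_1\le R\lambda,\qquad\|\xi\|_1\le\lambda.
\end{equation}
This is a norm, and setting $\lambda=1$ gives the LP description. Every point is both a client and a facility, so $\OPT=\min_{|S|=s}f(\one_S)$.

In the Yes case, the $R^2$ draws for the elements of $T$ contain at most $R/2$ repetitions in expectation. So with probability at least $1-2/R$, the set $\bigcup_{\sigma\in T}Y_\sigma$ has at least $s$ points. Taking $\mu=\one_T$ and $\xi=0$ gives $\OPT\le1$.

For the No case, we claim that with probability at least $0.9$, all $S\subseteq[m]$ of size $s$ and all $T\subseteq\Omega$ satisfy
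\begin{equation}\label{eq:sampler}
\sum_{\sigma\in T}|Y_\sigma\cap S|\le(6+2b)|T|+R^2\log m.
\end{equation}
Indeed, the number of draws for $T$ that land in $S$ has mean at most $|T|$. By the Chernoff bound and a union bound, the failure probability is at most
\[\sum_{i\ge1}m^{R^2}\,2^{bi}\,2^{-(6+2b)i-R^2\log m}<0.1.\]

Fix $S$ of size $s$, and let $a_\sigma=\max(0,|Y_\sigma\cap S|-6-2b)$. Then $a_\sigma\le R$, and $\sum_\sigma a_\sigma\le R^2\log m$ by~\eqref{eq:sampler}. Hence $\sum_\sigma a_\sigma\mu_\sigma\le R\log m\cdot\topn_R(\mu)$ for every $\mu\ge0$. Now take $v=\one_S$ in~\eqref{eq:newnorm} and sum the first inequality over $S$. This gives
\[s\le\lambda+(6+2b)R\lambda+R\log m\cdot M\lambda,\]
which is the claimed bound on $\lambda=f(\one_S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}(a)]
By sparsification~\cite{IPZ}, it suffices to decide 3SAT with $N$ clauses in time $2^{o(N)}$. Dinur's PCP theorem~\cite{Dinur} converts such an instance into a 3CNF formula with $M=N\log^{O(1)}N$ clauses. This formula is satisfiable if the original one is. Otherwise, every assignment violates at least $\delta M$ clauses, for an absolute constant $\delta>0$.

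Let $R=M^C$ for a large integer constant $C$. Choose $R$ \emph{bundles}, each consisting of $\ell=\lceil\ln(4R)/\delta\rceil$ independent random clauses. Except with probability $2^MR^M(1-\delta)^{\ell M}\le2^{-M}$, every $M$ bundles together contain more than $(1-\delta)M$ distinct clauses.

Split the variables into at most $\lceil\sqrt M\rceil$ \emph{blocks}, each with at most $q=3\lceil\sqrt M\rceil$ variables. We read an assignment to a block as an integer in $[0,2^q)$. An element of $\Omega$ is a bundle together with an assignment to all blocks that it touches, satisfying all of its clauses. Thus $\log|\Omega|=O(\sqrt M\log M)$.

Let $\Pi$ be the set of the first $q(3\ell R)^2+1$ primes. A \emph{fingerprint} modulo $\pi\in\Pi$ assigns a residue modulo $\pi$ to every block. It \emph{matches} $\sigma\in\Omega$ if every block value in $\sigma$ has the assigned residue. Define
\[h(\mu)=\max_{\pi\in\Pi}\ \min\Bigl\{\|\nu\|_1:\ \nu\ge0,\ \ \mu_\sigma\le\sum_{\phi\text{ matching }\sigma}\nu_\phi\ \ \forall\sigma\in\Omega\Bigr\},\]
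where $\nu$ is indexed by the fingerprints $\phi$ modulo $\pi$. This is an LP norm of size $2^{O(\sqrt M\log M)}$.

Suppose the formula is satisfiable. Let $T$ consist of the restrictions of a satisfying assignment to the $R$ bundles. For every $\pi$, a single fingerprint matches all of $T$, so $h(\one_T)\le1$.

Suppose it is unsatisfiable, and let $T\subseteq\Omega$ have at most $R$ elements. These elements contain at most $3\ell R$ block values, and each nonzero difference of two values has at most $q$ prime divisors. So some $\pi\in\Pi$ divides none of the nonzero differences. The elements of $T$ that match one fingerprint modulo $\pi$ then agree on all common blocks. Hence they belong to distinct bundles, and a single assignment satisfies all those bundles. So there are fewer than $M$ of them. Summing the covering constraints over $T$ gives $\mu(T)\le M\,h(\mu)$, which is the No case.

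Lemma~\ref{lem:compress} now gives a gap of $\Omega(R/(M\log R))$, with $k\le R^3$ and $\log L=O(\sqrt M\log M)$. For large $C$, this gap exceeds $k^{1/3-\eps}\log^cL$. A polynomial-time algorithm with that factor would therefore decide 3SAT in time $2^{O(\sqrt M\log M)}=2^{o(N)}$.
\end{proof}

For part~(b), we use the Hypergraph Dense versus Random Conjecture of~\cite{CDM} with ambient log-density $1/\eta$ and planted log-density $1/\eta-1$. It implies the following.

\begin{conjecture}
Fix $\eta\in(0,1/2)$, let $a=1+1/\eta$, and fix an integer $r\ge a/\eta$. No randomized polynomial-time algorithm distinguishes between the following $r$-uniform hypergraphs on $R$ vertices.
\begin{itemize}
\item \textbf{Random:} each edge is present independently with probability $R^{a-r}$.
\item \textbf{Dense:} some set of $q=\lceil(rR)^\eta\rceil$ vertices contains at least $R$ edges.
\end{itemize}
\end{conjecture}

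\begin{proof}[Proof of Theorem~\ref{thm:hard}(b)]
Let $\Omega$ be the set of edges, and let $h(\mu)=\frac1q\sum_i\max_{e\ni i}\mu_e$, where $i$ ranges over the vertices. This is an LP norm of size $R^{O(1)}$. The Dense case is a Yes instance.

In the Random case, a set of $v\le R^{1-\eta}$ vertices contains at most $R^{a-\eta r}\le1$ edges in expectation. By the Chernoff bound and a union bound, with high probability every such set contains at most $v(6+2\log R)$ edges. So for large $R$, every edge set $E'$ covers at least $R^{-\eta}\min(R,|E'|)$ vertices. Integrating over the level sets of $\mu$ gives $\topn_R(\mu)\le R^\eta q\,h(\mu)$. This is the No case with $M=O(R^{2\eta})$. Apply Lemma~\ref{lem:compress} with $b=O(\log R)$ and $\eta<\min(\eps,1/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}(c)]
Let $\varphi$ be a CNF formula with $N>4$ variables, and let $C$ be a large integer constant. Choose a power of two $R\in[N^C,2N^C)$. Put $J=2C+1$, so that $N^J>R^2$, and put $M=JN^2+1$. Let $E\in\mathbb F_R[X]$ be irreducible of degree $N$.

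Identify an assignment with the polynomial $p$ of degree less than $N$ that has it as its coefficient vector. Let $p_i=p^{N^i}\bmod E$. In the ground set $\Omega=\mathbb F_R^{1+J}$, define the Parvaresh--Vardy codeword
\[T_p=\{(a,p_0(a),\dots,p_{J-1}(a)):a\in\mathbb F_R\}.\]
Let
\[U=\{y\in[0,1]^\Omega:\|y\|_1\le R,\ \ y(T_p)\le M\text{ for all }p\text{ satisfying }\varphi\},\qquad h(\mu)=\frac1M\max_{y\in U}\langle y,\mu\rangle.\]
If $p$ satisfies $\varphi$, then $h(\one_{T_p})\le1$. If $\varphi$ is unsatisfiable, then $h=\topn_R/M$. So this is an instance of $(R,M)$-Gap Selection. With $b=O(\log R)$, Lemma~\ref{lem:compress} gives a gap of $\Omega(R/(N^2\log R))$, which exceeds $k^{1/3-\eps}$ for large $C$.

It remains to show that the resulting norm $f$ can be evaluated in polynomial time. By~\eqref{eq:newnorm} and the equivalence of separation and optimization~\cite{GLS}, it suffices to separate over $U$. We use the list-recovery argument of~\cite{GUV}.

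Let $y\in[0,1]^\Omega$ satisfy $\|y\|_1\le R$. Call $\sigma$ \emph{heavy} if $y_\sigma\ge1/R$. There are at most $R^2<N^J$ heavy elements. So linear algebra gives a nonzero polynomial $Q(Y_0,\dots,Y_{J-1})$, of degree less than $N$ in each variable, that vanishes on the last $J$ coordinates of every heavy element.

If $y(T_p)>M$, then $T_p$ contains more than $JN^2$ heavy elements. The polynomial $Q(p_0(X),\dots,p_{J-1}(X))$ then has more roots than its degree, so it is zero. Thus $p$, viewed in the field $\mathbb F_R[X]/(E)$, is a root of $Q(Z,Z^N,\dots,Z^{N^{J-1}})$. This univariate polynomial is nonzero and has degree less than $N^J$. We find all its roots in polynomial time. For each root that is a $0$-$1$ assignment, we test whether it satisfies $\varphi$ and whether $y(T_p)>M$. This finds a violated constraint of $U$ whenever there is one.
\end{proof}

\end{document}
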